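\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[most]{tcolorbox}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathds 1}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Distribution-free regression with optimal accuracy and confidence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a procedure for linear regression in $\R^d$ that makes no assumption on the covariates $X$ and requires only that $\E(Y^2|X)\le m^2$. Given $N$ independent observations, its excess risk is at most $Cm^2(d+\log(2/\delta))/N$ with probability $1-\delta$. This is optimal, and it settles a problem left open by Mourtada, Va\v{s}kevi\v{c}ius and Zhivotovskiy. The bound extends to Hilbert spaces, with the effective dimension in place of $d$. We also show that the optimal error can be attained in time polynomial in $N$, $d$ and $1/\delta$. If learning parity with noise is subexponentially hard, it cannot be attained in time polynomial in $N$, $d$ and $\log(1/\delta)$.
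\end{abstract}

\section{Introduction}
This article is about linear regression with the squared loss when nothing at all is known about the law of the covariates. A one-dimensional example already indicates the error to aim for.

Fix $m>0$, $\delta\le 1/8$ and $N\ge\log(1/\delta)$, put $p=\log(1/4\delta)/2N$, and let
$$
(x,y)=\begin{cases}(1,\pm m) & \text{with probability } p,\\ (0,0)&\text{with probability } 1-p,\end{cases}
$$
where the sign is fixed but unknown. A linear function of $x$ predicts $y$ perfectly. However, with probability $(1-p)^N\ge4\delta$, a sample of size $N$ contains only zeros. Any prediction at $x=1$ misses one of the values $\pm m$ by at least $m$. Thus, for one of the two signs, with probability at least $2\delta$ the mean squared error is at least
\begin{equation}\label{eq:onedim}
pm^2\ge \frac{m^2\log(1/\delta)}{6N}.
\end{equation}

Now let $(X,Y)$ take values in $\R^d\times\R$. The \emph{risk} of a function $f$ is $R(f)=\E(f(X)-Y)^2$, and $R(\theta)\in[0,\infty]$ stands for the risk of $\inr{\cdot,\theta}$.

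\begin{definition}
A \emph{regression procedure} receives independent copies $(X_i,Y_i)_{i=1}^N$ of $(X,Y)$ and returns a function $\widehat f$, which need not be linear. Its \emph{excess risk} is
$$
\mathcal E(\widehat f)=R(\widehat f)-\inf_\theta R(\theta).
$$
\end{definition}

The following is the only condition we impose on the data.
\begin{tcolorbox}
\begin{assumption}\label{ass:main}
One is given $m>0$ for which $\E(Y^2|X)\le m^2$ almost surely.
\end{assumption}
\end{tcolorbox}
The vector $X$ need not have any moments, $Y$ may be heavy-tailed, and $\E(Y|X)$ need not be linear. Nontrivial guarantees for arbitrary $X$ require a condition of this kind, and they require nonlinear predictors \cite{MVZ,Shamir}. In dimension $d$ a term of order $m^2d/N$ is also unavoidable (Proposition \ref{prop:stat}). The benchmark is therefore that with probability at least $1-\delta$,
\begin{equation}\label{eq:goal}
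\mathcal E(\widehat f)\le Cm^2\,\frac{d+\log(2/\delta)}{N}.
\end{equation}

The setting goes back to the analysis of truncated least squares in \cite{GKKW}. Mourtada, Va\v{s}kevi\v{c}ius and Zhivotovskiy \cite{MVZ} showed that the estimator of Forster and Warmuth \cite{FW} has \emph{expected} excess risk at most $Cm^2d/N$. That says little about a typical sample, because the excess risk can be negative: as shown in \cite{MVZ}, both estimators can have excess risk of order $m^2$ with constant probability. To the best of our knowledge, the strongest high-probability bound available is the main result of \cite{MVZ},
\begin{equation}\label{eq:MVZ}
\mathcal E(\widehat f)\le Cm^2\,\frac{d\log(N/d)+\log(1/\delta)}{N}.
\end{equation}
Whether $\log(N/d)$ can be removed was left open there, and the procedure behind \eqref{eq:MVZ} is not computationally efficient.

Logarithm-free bounds for heavy-tailed regression are known when $X$ satisfies a norm equivalence or a small-ball condition \cite{AC,LL,LM}, or when its covariance is given \cite{MVZ}. Efficient algorithms under moment conditions on $X$ are studied in \cite{CHKRT}, and regression without a finite variance in \cite{TLSJ}.

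\begin{tcolorbox}
\begin{Question}\label{qu:main}
Is there a procedure that satisfies \eqref{eq:goal} under Assumption \ref{ass:main} alone? If so, can it be computed efficiently?
\end{Question}
\end{tcolorbox}

We answer the first part in a dimension-free form. Let $X$ take values in a separable Hilbert space $H$. For $\lambda\ge0$ define the \emph{effective dimension}
$$
r_\lambda=\inf_E\Big\{\dim E+\lambda^{-1}\E\|P_{E^\perp}X\|^2\Big\},
$$
where $E$ ranges over the finite-dimensional subspaces of $H$, and $0/0=0$. If $H=\R^d$ then $r_0\le d$ for every $X$. If $\Sigma=\E X\otimes X$ has finite trace and eigenvalues $(\lambda_i)$, then
$$
r_\lambda\le\sum_i\min\{1,\lambda_i/\lambda\}\le2\tr\big(\Sigma(\Sigma+\lambda I)^{-1}\big).
$$

\begin{tcolorbox}
\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $C$ and, for every $\lambda\ge0$, a procedure that depends only on $m$ and $\lambda$ and has the following property. Under Assumption \ref{ass:main}, for every $\delta\in(0,1)$, with probability at least $1-\delta$,
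$$
R(\widehat f)\le\inf_{\theta\in H}\big\{R(\theta)+\lambda\|\theta\|^2\big\}+Cm^2\,\frac{r_\lambda+\log(2/\delta)}{N}.
$$
In particular, for $H=\R^d$ and $\lambda=0$ the procedure satisfies \eqref{eq:goal}.
\end{theorem}
\end{tcolorbox}

The output is a single linear function, truncated to $[-m,m]$, and one procedure serves all confidence levels. For $\lambda>0$ this is an oracle inequality for ridge regression with leading constant $1$. Unlike the bounds in \cite{CDV,MR}, it does not require $X$ to be bounded.

The answer to the second part of Question \ref{qu:main} depends on the confidence level. Below, ${\rm poly}(N,d)$ is also allowed to be polynomial in the bit length of the data.

\begin{tcolorbox}
\begin{theorem}[Efficient Procedure]\label{thm:efficient}
Let $H=\R^d$, $\delta\le1/2$ and $t=\log(2/\delta)$. For every integer $q\ge1$ there is a randomized procedure that runs in time ${\rm poly}(N,d)\,e^{Ct/q}$ and, under Assumption \ref{ass:main}, satisfies
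$$
\mathcal E(\widehat f)\le Cm^2\,\frac{qd+t}{N}
$$
with probability at least $1-\delta$. Here $C$ is an absolute constant.
\end{theorem}
\end{tcolorbox}

With $q=1$ one obtains \eqref{eq:goal} in time ${\rm poly}(N,d,1/\delta)$. With $q=\lceil t\rceil$ the time is polynomial for every $\delta$, but the error is of order $m^2dt/N$. Some loss is necessary, provided that \emph{learning parity with noise} is hard.

In that problem one observes independent pairs $(\xi,Y)$, with $\xi$ uniform in $\{-1,1\}^p$, and has to decide between two alternatives. In the first, $Y$ is an independent uniform sign. In the second, $Y=\prod_{i\in S}\xi_i$ for an unknown set $S$, except that each label is flipped independently with probability $1/10$. The algorithm of \cite{BKW} solves this in time $2^{O(p/\log p)}$, and no algorithm running in time $\exp(p^\beta)$ with $\beta<1$ is known.

\begin{tcolorbox}
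\begin{theorem}[Lower Bound]\label{thm:hard}
Let $\beta\in(1/2,1)$. Suppose that no randomized algorithm solves the problem above, for all large $p$, in time $\exp(p^\beta)$ and with error probability at most $1/3$. Then there is $c=c(\beta)>0$ such that for every integer $A\ge1$, no procedure running in time $(Nd\log(2/\delta))^A$ guarantees
\begin{equation}\label{eq:hard}
\mathcal E(\widehat f)\le A\,e^{(\log N)^{c}}\left(\frac{d^A+\log(1/\delta)}{N}\right)^{1/A}
\end{equation}
with probability $1-\delta$, for all $N,d,\delta$ and all laws on $\{-1,1\}^d\times\{-1,1\}$. The running time includes evaluating $\widehat f$ at a point.
\end{theorem}
\end{tcolorbox}

This rules out efficient versions of both \eqref{eq:goal} and \eqref{eq:MVZ} that work for all $\delta$, even with a polylogarithmic loss. The situation differs from mean estimation, where the optimal tradeoff is attainable in polynomial time \cite{Hopkins}. We do not determine the exact loss that polynomial-time procedures must incur when $\delta$ is very small.

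\vskip0.3cm
The method is adapted from the work of Abdalla and Mendelson \cite{AM} on covariance estimation. They obtain an error that scales with the size of each direction. To do so they use a crude distance oracle, built from trimmed second moments, and split the space into a low-dimensional subspace, handled by VC theory, and its complement, handled by a trace bound. We use the same scheme to estimate differences of risks with a direction-dependent error (Theorem \ref{thm:dev}).

The arguments in \cite{AM}, and the related ones in \cite{BM}, assume an $L_4$--$L_2$ norm equivalence. It ensures that the trimmed second moment behaves like a quadratic form. For an arbitrary $X$ this fails, and the level sets can be far from convex. The new ingredient, Lemma \ref{lem:ellipsoid}, is that in dimension $r$ a \emph{random} ellipsoid captures each point of such a level set with probability $e^{-4r}$. That costs an additive term of order $r$, rather than $r\log(N/r)$.

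\vskip0.3cm
We end with notation and standard tools. Let $T_a(z)=\max\{-a,\min\{z,a\}\}$ and $\eta=\eta(X)=\E(Y|X)$. The orthogonal projection onto $E$ is $P_E$, the empirical mean is $\PP_N$, and $(\eps_i)$ are independent random signs. The letters $C,C_1$ denote absolute constants that may vary, and $a\lesssim b$ means $a\le Cb$. By rescaling, \textbf{we assume from Section \ref{sec:oracle} onwards that $m=1$}. Hence $|\eta|\le1$ and $\E((1+|Y|)^2|X)\le4$.

Besides symmetrization and Bernstein's inequality, we use three facts.
\begin{itemize}
\item \emph{Contraction} \cite{LT}. If $\phi_i$ is $L_i$-Lipschitz and $\phi_i(0)=0$, then for every $V\subset\R^N$, $\E\sup_{z\in V}|\sum_i\eps_i\phi_i(z_i)|\le2\E\sup_{z\in V}|\sum_i\eps_iL_iz_i|$.
\item \emph{The VC bound} \cite{Vershynin}. If $\mathcal S$ is a family of subsets of a finite set $I$, of VC-dimension at most $r$, then $\E\sup_{S\in\mathcal S}|\sum_{i\in S}\eps_i|\lesssim\sqrt{(r+1)|I|}$.
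\item \emph{Talagrand's inequality} \cite{Massart}. Let $(\zeta_i)$ be independent, and let $\mathcal F$ be a countable class with $|f|\le b$ and $\sum_i\E f^2(\zeta_i)\le v$ for all $f\in\mathcal F$. Set $S=\sup_f|\sum_i(f(\zeta_i)-\E f(\zeta_i))|$. Then $S\lesssim\E S+\sqrt{vs}+bs$ with probability at least $1-e^{-s}$.
\end{itemize}

Section \ref{sec:lower} contains the lower bounds. The random ellipsoid is constructed in Section \ref{sec:oracle} and used in Section \ref{sec:dev} to prove the direction-dependent estimate. Theorems \ref{thm:main} and \ref{thm:efficient} are derived from that estimate in Sections \ref{sec:main} and \ref{sec:efficient}. Two auxiliary lemmas are proved in the Appendix.

\section{Lower Bounds}\label{sec:lower}
We first record the well-known fact that \eqref{eq:goal} cannot be improved.

\begin{proposition}\label{prop:stat}
Let $\delta\le1/8$ and $N\ge\max\{d,\log(1/\delta)\}$. For every procedure there is a law with $|Y|\le m$ under which, with probability greater than $\delta$,
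$$
\mathcal E(\widehat f)\ge m^2\,\frac{\max\{d,\log(1/\delta)\}}{16N}.
$$
\end{proposition}
\begin{proof}
By \eqref{eq:onedim}, only the term $d$ has to be treated. Choose uniform signs $s_1,\dots,s_d$. Let $(X,Y)=(e_j,s_jm)$ with probability $1/2N$ for each $j$, and $(X,Y)=(0,0)$ otherwise. Then $\inf_\theta R(\theta)=0$.

Each $e_j$ is missing from the sample with probability at least $1/2$. In that case $|\widehat f(e_j)-s_jm|\ge m$ with conditional probability at least $1/2$. The number of indices with such an error is at most $d$ and has mean at least $d/4$, so it is at least $d/8$ with probability at least $1/7$. The same is then true for some fixed choice of signs.
\end{proof}

The computational bound rests on the observation that a procedure with very high confidence must succeed on samples in which rare points are heavily over-represented. We make rare the points at which a parity differs from a low-degree polynomial. Interpolating a parity in this way is an idea from Daniely's work on half-spaces \cite{Daniely}.

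\medskip
\noindent\textbf{Proof of Theorem \ref{thm:hard}.}
Fix $a\in(1/2,\beta)$, set $c=a-1/2$, and suppose that a procedure satisfying \eqref{eq:hard} exists. Let $p$ be large and $D=\lceil p^a\rceil$. Let $X$ be the vector of all multilinear monomials in $\xi$ of degree at most $D$. Its dimension satisfies $2^D\le d\le(p+1)^D$. Denote by $\mu$ the law of $(X,Y)$ when the labels are a noisy parity on $S$.

\smallskip
\noindent\textbf{Step 1 - a law with a good linear predictor.}
The parity is a function of $w=\sum_{i\in S}\xi_i$. The values of $w$ in $[-D,D]$ are $2$-separated, and there are at most $D+1$ of them. Lagrange interpolation gives a polynomial $Q$ of degree at most $D$ such that $Q(w)$ equals the parity outside $O=\{|w|>D\}$. Each factor in the Lagrange formula is at most $p$ in absolute value, so
$$
|Q(w)-Y|\le\Lambda:=(D+1)p^D+1
$$
everywhere. Moreover, $Q(w)=\inr{X,\theta}$ for some $\theta$. By Hoeffding's inequality, $\mu(O)\le\omega:=2\exp(-p^{2c}/2)$.

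Let $\nu$ have density proportional to $\one_{O^c}+\Lambda^{-2}\one_O$ with respect to $\mu$. The normalizing constant lies in $[1-\omega,1]$, and $O$ depends only on $\xi$. Therefore
$$
R_\nu(\theta)\le\frac4{10}+\frac{\omega}{1-\omega},\qquad \mu\le\nu\ \text{ on }O^c,\qquad {\rm KL}(\mu\|\nu)\le2\omega\log\Lambda.
$$

\noindent\textbf{Step 2 - change of measure.}
Set $N=d^{2A}$ and $\log(1/\delta)=\lceil20N\omega\log\Lambda\rceil+10$. Neither depends on $S$. For large $p$ we have $\log N\le p$ and, since $a>2c$,
$$
\frac{d^A+\log(1/\delta)}{N}\le\exp(-p^{2c}/3).
$$
Thus the right-hand side of \eqref{eq:hard} is at most $A\exp(p^c-p^{2c}/3A)$, which tends to $0$. It follows that the event $F=\{R_\nu(\widehat f)>0.45\}$ has probability at most $\delta$ when the sample is drawn from $\nu$. By the data processing inequality, when the sample is drawn from $\mu$ its probability is at most
$$
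\frac{N\,{\rm KL}(\mu\|\nu)+\log2}{\log(1/\delta)}\le\frac1{10}.
$$

\noindent\textbf{Step 3 - the test.}
Since $|Y|=1$, replacing $\widehat f$ by $T_1\widehat f$ does not increase the loss, and it makes the loss at most $4$. Hence, outside $F$, $R_\mu(T_1\widehat f)\le0.45+4\omega\le1/2$. On the other hand, if the labels are independent signs then every function has risk at least $1$.

Run the procedure on $N$ examples, and compare the empirical risk of $T_1\widehat f$ on $10^4$ new examples with $3/4$. This decides between the alternatives with error probability less than $1/3$. The running time is $\exp(O_A(p^a\log p))\le\exp(p^\beta)$, a contradiction. \qed

\section{A Random Ellipsoid as a Distance Oracle}\label{sec:oracle}
Let $Z$ be an arbitrary random vector in a Euclidean space $E$ of dimension at most $r$, where $r\ge1$. We need to describe the level sets of the truncated second moment $v\mapsto\E\min\{\inr{Z,v}^2,1\}$.

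For a positive semi-definite operator $\Gamma$ on $E$, put
$$
q_\Gamma(z)=\sup\{\inr{z,v}^2:\ \inr{\Gamma v,v}\le1\}.
$$
If $z$ is in the range of $\Gamma$ then $q_\Gamma(z)=\|\Gamma^{-1/2}z\|^2$, with the inverse taken on that range. Otherwise $q_\Gamma(z)=\infty$.

\begin{lemma}\label{lem:ellipsoid}
For every $\tau>0$ there is a random positive semi-definite operator $\Gamma$ with the following property. If $v\in E$ satisfies $\E\min\{\inr{Z,v}^2,1\}\le\tau$, then with probability at least $e^{-4r}$,
\begin{equation}\label{eq:ellipsoid}
\inr{\Gamma v,v}\le16r\qquad\text{and}\qquad\E_Z\min\{q_\Gamma(Z),1\}\le9\tau.
\end{equation}
\end{lemma}

The point is that the law of $\Gamma$ does not depend on $v$. The proof combines two known devices. One is to condition a small sample on missing the exceptional points, as in the work of Clarkson and Shor \cite{CS}. The other is the exchangeability of leverage scores, as in \cite{FW,Cohen}.

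\begin{proof}
If $\tau>1/2$, take $\Gamma=0$. Otherwise let $p=\lceil r/\tau\rceil\le2r/\tau$, and set $\Gamma=\sum_{j=1}^pZ_j\otimes Z_j$ for independent copies $Z_j$ of $Z$.

Fix $v$ and let $O=\{z:|\inr{z,v}|>1\}$, so that $\PP(Z\in O)\le\tau$. The probability that no $Z_j$ belongs to $O$ is at least
$$
(1-\tau)^p\ge4^{-\tau p}\ge16^{-r}.
$$
Condition on that event. The $Z_j$ are then independent with law $\nu$, the law of $Z$ conditioned on $Z\notin O$. Since $\int\inr{z,v}^2d\nu\le2\tau$, the conditional mean of $\inr{\Gamma v,v}$ is at most $4r$.

Let $Z_{p+1}$ be one more independent point with law $\nu$, and consider the matrix with rows $Z_1,\dots,Z_{p+1}$. The diagonal entries of the orthogonal projection onto its column space are exchangeable, and their sum is at most $r$. The last of them is
$$
\sup_{u}\frac{\inr{Z_{p+1},u}^2}{\inr{\Gamma u,u}+\inr{Z_{p+1},u}^2}=\frac{q_\Gamma(Z_{p+1})}{1+q_\Gamma(Z_{p+1})}\ge\frac12\min\{q_\Gamma(Z_{p+1}),1\},
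$$
where $\infty/\infty=1$. Hence the conditional mean of $\int\min\{q_\Gamma,1\}d\nu$ is at most $2r/(p+1)\le2\tau$.

By Markov's inequality, with conditional probability at least $1/2$ we have both $\inr{\Gamma v,v}\le16r$ and $\int\min\{q_\Gamma,1\}d\nu\le8\tau$. As $\PP(Z\in O)\le\tau$, this gives \eqref{eq:ellipsoid}. Finally, $16^{-r}/2\ge e^{-4r}$.
\end{proof}

\section{Deviations in Orthogonal Subspaces}\label{sec:dev}
Fix $\lambda\ge0$ with $r_\lambda<\infty$. We measure the size of a direction $u\in H$ by
$$
\sigma^2(u)=\E\min\{\inr{X,u}^2,1\}+\lambda\|u\|^2.
$$

\begin{definition}
Let $b\ge1$. A measurable function $h(x,y,z)$ on $H\times\R\times\R$ is \emph{$b$-regular} if for every $(x,y)$, the function $h(x,y,\cdot)$ vanishes at $0$, is $b(1+|y|)$-Lipschitz, and has total variation at most $b$. We write $h_u=h(X,Y,\inr{X,u})$.
\end{definition}

A $b$-regular function satisfies $|h(x,y,z)|\le b(1+|y|)\min\{|z|,1\}$. In addition,
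\begin{equation}\label{eq:var}
|h_u|\le b\qquad\text{and}\qquad\E h_u^2\le4b^2\sigma^2(u).
\end{equation}

\begin{theorem}\label{thm:dev}
For every $b\ge1$ and $\eps\in(0,1)$ there is a constant $C(b,\eps)$ such that if $h$ is $b$-regular and $t\ge1$, then with probability at least $1-e^{-t}$, for every $u\in H$,
$$
|\PP_Nh_u-\E h_u|\le\eps\,\sigma^2(u)+C(b,\eps)\frac{r_\lambda+t}{N}.
$$
\end{theorem}

The proof occupies the rest of this section. It involves a parameter $\alpha\in(0,1)$, which will be chosen to depend only on $b$ and $\eps$.

\subsection{Large and Small Directions}
Set $D=r_\lambda+1$, and choose $E_0$ with $\dim E_0+\lambda^{-1}\E\|P_{E_0^\perp}X\|^2\le D$. Let $E$ be spanned by $E_0$ and by the eigenvectors of the second moment operator of $P_{E_0^\perp}X$ whose eigenvalues exceed $\alpha^2\lambda$. Put $Z=P_EX$ and $W=P_{E^\perp}X$. Then
\begin{equation}\label{eq:split}
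\dim E\le r:=\lceil D/\alpha^2\rceil,\qquad\E\|W\|^2\le\lambda D,\qquad\E\inr{W,u}^2\le\alpha^2\lambda\|u\|^2.
\end{equation}
When $\lambda=0$ we have $W=0$ almost surely, and all the terms below that involve $W$ vanish.

Fix $\rho>0$ and let $U$ be a countable dense subset of $\{u:\sigma(u)\le\rho\}$. By continuity, it suffices to bound the deviations on $U$. For $u\in U$,
\begin{equation}\label{eq:proj}
\E\min\{\inr{Z,P_Eu}^2,1\}\le2\E\min\{\inr{X,u}^2,1\}+2\E\inr{W,u}^2\le2\rho^2.
\end{equation}
Also, if $L=L(X,Y)$ satisfies $0\le L\le b(1+|Y|)$, then $\E(L^2|X)\le4b^2$, and by \eqref{eq:split},
\begin{equation}\label{eq:tail}
\E\sup_{u\in U}\Big|\frac1N\sum_{i=1}^N\eps_iL_i\inr{W_i,u}\Big|\le\frac\rho{\sqrt\lambda}\Big(\frac{\E L^2\|W\|^2}{N}\Big)^{1/2}\le2b\rho\sqrt{\frac rN}.
\end{equation}

\subsection{A Single Ellipsoid}
Call a positive semi-definite operator $\Gamma$ on $E$ \emph{admissible} if $\E\min\{q_\Gamma(Z),1\}\le18\rho^2$. Set
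$$
U_\Gamma=\{u\in U:\inr{\Gamma P_Eu,P_Eu}\le16r\}.
$$

\begin{lemma}\label{lem:cell}
If $\Gamma$ is admissible and $s>0$, then with probability at least $1-e^{-s}$,
\begin{equation}\label{eq:cell}
\sup_{u\in U_\Gamma}|\PP_Nh_u-\E h_u|\le Cb\Big(\alpha\rho^2+\frac{r+s}{\alpha N}\Big).
\end{equation}
\end{lemma}
\begin{proof}
The event $A=\{q_\Gamma(Z)>1\}$ depends only on $X$, and $\PP(A)\le18\rho^2$. With $v=P_Eu$, write
$$
h_u=h_u\one_{A^c}+h_v\one_A+(h_u-h_v)\one_A.
$$
Denote by $(I)$, $(II)$ and $(III)$ the expected suprema over $U_\Gamma$ of the absolute deviations of these three terms.

\smallskip
\noindent\textbf{The term $(I)$.} Let $L=b(1+|Y|)\one_{A^c}$. On $A^c$ the vector $Z$ is in the range of $\Gamma$, so $\inr{Z,v}=\inr{\Gamma^{-1/2}Z,\Gamma^{1/2}v}$. Since $\|\Gamma^{1/2}v\|\le4\sqrt r$,
$$
\E\sup_{u\in U_\Gamma}\Big|\frac1N\sum_{i=1}^N\eps_iL_i\inr{Z_i,v}\Big|\le4\sqrt r\,\Big(\frac{4b^2\,\E q_\Gamma(Z)\one_{A^c}}{N}\Big)^{1/2}\lesssim b\rho\sqrt{\frac rN}.
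$$
As $\inr{X,u}=\inr{Z,v}+\inr{W,u}$, symmetrization, contraction and \eqref{eq:tail} give $(I)\lesssim b\rho\sqrt{r/N}$.

\smallskip
\noindent\textbf{The term $(II)$.} Symmetrize, condition on the sample, and let $I$ be the set of indices for which $A$ occurs. By the Jordan decomposition, $h(X_i,Y_i,\cdot)=\phi_i^+-\phi_i^-$, where $\phi_i^\pm$ are continuous, non-decreasing and take values in $[-b,b]$. Thus
$$
h(X_i,Y_i,z)=\int_{-b}^b\big(\one\{\phi_i^+(z)>a\}-\one\{\phi_i^-(z)>a\}\big)\,da.
$$
For a fixed $a$ and a fixed sign, $\{\phi_i^\pm>a\}=(z_i,\infty)$ for some $z_i\in[-\infty,\infty]$. As $v$ ranges over $E$, the sets $\{i\in I:\inr{Z_i,v}>z_i\}$ form a family of VC-dimension at most $r+1$. Indeed, an index with $z_i$ infinite cannot be shattered, and on the other indices these sets are cut out by homogeneous half-spaces in $E\times\R$. Applying the VC bound and integrating over $a$,
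$$
(II)\lesssim\frac bN\,\E\sqrt{r|I|}\le b\sqrt{\frac{r\PP(A)}N}\lesssim b\rho\sqrt{\frac rN}.
$$

\noindent\textbf{The term $(III)$.} We have $|h_u-h_v|\one_A\le g_u:=b(1+|Y|)\one_A|\inr{W,u}|$. Hence the deviation of this term is at most $2\E g_u+|\PP_Ng_u-\E g_u|$. By the Cauchy--Schwarz inequality and \eqref{eq:split},
$$
\E g_u\le2b\sqrt{\PP(A)}\cdot\alpha\rho\lesssim b\alpha\rho^2.
$$
Symmetrization, contraction and \eqref{eq:tail} show that $\E\sup_{u\in U}|\PP_Ng_u-\E g_u|\lesssim b\rho\sqrt{r/N}$.

\smallskip
Combining the three bounds with \eqref{eq:var} and Talagrand's inequality, with probability at least $1-e^{-s}$ the supremum in \eqref{eq:cell} is at most
$$
Cb\Big(\alpha\rho^2+\rho\sqrt{\frac{r+s}{N}}+\frac sN\Big).
$$
The claim follows because $2\rho\sqrt x\le\alpha\rho^2+x/\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dev}}
Let $\Gamma$ be the random operator from Lemma \ref{lem:ellipsoid} for $\tau=2\rho^2$, drawn independently of the sample. Given $s>0$, say that $\Gamma$ is \emph{bad} for the sample if it is admissible and \eqref{eq:cell} fails with $s+4r$ in place of $s$. By Lemma \ref{lem:cell}, Fubini's theorem and Markov's inequality, with probability at least $1-e^{-s}$ the sample satisfies
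$$
\PP_\Gamma(\Gamma\text{ is bad})<e^{-4r}.
$$
Fix such a sample and let $u\in U$. By \eqref{eq:proj} and Lemma \ref{lem:ellipsoid}, with $\PP_\Gamma$-probability at least $e^{-4r}$ the operator $\Gamma$ is admissible and $u\in U_\Gamma$. At least one of these operators is not bad. Therefore
\begin{equation}\label{eq:ball}
\sup_{\sigma(u)\le\rho}|\PP_Nh_u-\E h_u|\lesssim b\Big(\alpha\rho^2+\frac{r+s}{\alpha N}\Big).
\end{equation}

For $j\ge0$, apply \eqref{eq:ball} with $\rho_j^2=2^j/(\alpha^2N)$ and $s_j=t+j+1$. The failure probabilities add up to less than $e^{-t}$, and $(j+1)/(\alpha N)\le\alpha\rho_j^2$. Given $u\in H$, the smallest $j$ with $\sigma(u)\le\rho_j$ satisfies $\rho_j^2\le2\sigma^2(u)+1/(\alpha^2N)$. Hence, with probability at least $1-e^{-t}$, for every $u$,
$$
|\PP_Nh_u-\E h_u|\le C_1b\Big(\alpha\sigma^2(u)+\frac{r+t}{\alpha N}\Big),
$$
where $C_1\ge1$ is absolute. Choose $\alpha=\eps/(C_1b)$, and recall that $r\le2(r_\lambda+1)/\alpha^2$. \qed

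\section{Regression in a Hilbert Space}\label{sec:main}
The procedure is trained with linear functions truncated at the level $11$, and it predicts with the truncation at the level $1$. Truncation destroys convexity, but the gap between the two levels restores the part of it that we need. Set
$$
\ell(z,y)=(T_{11}(z)-y)^2\qquad\text{and}\qquad\Phi(\theta)=\E\,\ell(\inr{X,\theta},Y)+\lambda\|\theta\|^2.
$$

\begin{lemma}\label{lem:convex}
Let $\theta,\theta^*\in H$ and $\bar\theta=(\theta+\theta^*)/2$. Then
\begin{align*}
R\big(T_1\inr{\cdot,\theta}\big)+\tfrac14\sigma^2(\theta-\theta^*)\le{}& R(\theta^*)+\lambda\|\theta^*\|^2\\
&+\tfrac12\big(\Phi(\theta)-\Phi(\theta^*)\big)+\big(\Phi(\theta)-\Phi(\bar\theta)\big).
\end{align*}
\end{lemma}
\begin{proof}
Condition on $X$, and let $z,z^*,\bar z$ be the values of the three linear functions. Put $g(z)=(T_{11}(z)-\eta)^2$. Since $|\eta|\le1$, we have $g(z)\le(z-\eta)^2$ for all $z$. We claim that
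\begin{equation}\label{eq:pointwise}
\tfrac32g(z)-\tfrac12g(z^*)-g(\bar z)\ge(T_1(z)-\eta)^2-(z^*-\eta)^2+\tfrac14\min\{(z-z^*)^2,1\}.
\end{equation}
If $|z|\le11$, the left-hand side is at least
$$
\tfrac32(z-\eta)^2-\tfrac12(z^*-\eta)^2-(\bar z-\eta)^2=(z-\eta)^2-(z^*-\eta)^2+\tfrac14(z-z^*)^2,
$$
and $(z-\eta)^2\ge(T_1(z)-\eta)^2$. If $|z|>11$, then $g(z)\ge100$ and $g(\bar z)\le144$. The left-hand side is then at least $6-(z^*-\eta)^2$, while $(T_1(z)-\eta)^2\le4$. This proves \eqref{eq:pointwise}.

Take expectations, noting that the terms $\E(Y-\eta)^2$ cancel, and add $\lambda$ times the inequality
$$
\tfrac32\|\theta\|^2-\tfrac12\|\theta^*\|^2-\|\bar\theta\|^2\ge-\|\theta^*\|^2+\tfrac14\|\theta-\theta^*\|^2.\qedhere
$$
\end{proof}

\subsection{The Procedure}
Let $\gamma=1/12$ and $M=2\cdot10^6$. The distance oracle is
$$
\widehat\sigma^2(u)=\PP_N\min\{\inr{X,u}^2,1\}+\lambda\|u\|^2.
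$$
The evidence that $\theta'$ is better than $\theta$ is measured by
\begin{align*}
\Psi(\theta,\theta')={}&\PP_N\,T_M\big(\ell(\inr{X,\theta},Y)-\ell(\inr{X,\theta'},Y)\big)\\
&+\lambda\|\theta\|^2-\lambda\|\theta'\|^2-\gamma\,\widehat\sigma^2(\theta-\theta').
\end{align*}
Fix a countable dense set $H_0\subset H$. Let $\widehat\theta$ minimize $\sup_{\theta'\in H}\Psi(\theta,\theta')$ over $\theta\in H_0$, up to an additive error $1/N$. The output is
$$
\widehat f(x)=T_1(\inr{x,\widehat\theta}).
$$
Min-max estimators based on truncated differences of losses were introduced by Audibert and Catoni \cite{AC}. Distance oracles are used to compare candidates in \cite{LM}.

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $r_\lambda<\infty$. Set $t=\log(3/\delta)$.

\smallskip
\noindent\textbf{Step 1 - the mean of $\Psi$.}
For all $z,z'$ and $y$,
$$
|\ell(z,y)-\ell(z',y)|\le22(22+2|y|)\min\{|z-z'|,1\}.
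$$
Thus the difference of losses in $\Psi$ has second moment at most $528^2\sigma^2(\theta-\theta')$. Since $|T_M(x)-x|\le x^2/4M$ and $528^2/4M\le\gamma/2$,
\begin{equation}\label{eq:mean}
-\tfrac32\gamma\,\sigma^2(\theta-\theta')\le\E\Psi(\theta,\theta')-\big(\Phi(\theta)-\Phi(\theta')\big)\le-\tfrac12\gamma\,\sigma^2(\theta-\theta').
\end{equation}

\noindent\textbf{Step 2 - the fluctuations of $\Psi$.}
Fix $\theta_0\in H$ and $a,a'\in[0,1]$. The random part of $\Psi(\theta_0+au,\theta_0+a'u)$ is $\PP_Nh_u$, where
$$
h(x,y,z)=T_M\big(\ell(\inr{x,\theta_0}+az,y)-\ell(\inr{x,\theta_0}+a'z,y)\big)-\gamma\min\{(a-a')^2z^2,1\}.
$$
As a function of $z$, the argument of $T_M$ is continuous and piecewise quadratic with at most five pieces. It therefore has at most ten intervals of monotonicity, and the total variation of $h(x,y,\cdot)$ is at most $20M+1$. The Lipschitz constant is at most $45+4|y|$, so $h$ is $21M$-regular. By Theorem \ref{thm:dev}, with probability at least $1-\delta/3$, for every $u\in H$,
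\begin{equation}\label{eq:fluct}
|(\Psi-\E\Psi)(\theta_0+au,\theta_0+a'u)|\le\tfrac12\gamma\,\sigma^2(u)+\Delta,\qquad\Delta:=C\,\frac{r_\lambda+t}N.
\end{equation}
We may take $C\ge1$, so that $\Delta\ge1/N$.

\smallskip
\noindent\textbf{Step 3 - conclusion.}
Let $\theta_1\in H_0$ minimize $\Phi$ over $H$ up to $1/N$; it exists because $\Phi$ is continuous. Let $\theta^*$ minimize $R(\theta)+\lambda\|\theta\|^2$ up to $1/N$. Both points are deterministic. With probability at least $1-\delta$, \eqref{eq:fluct} holds for the three triples
$$
(\theta_0,a,a')=(\theta_1,0,1),\quad(\theta^*,1,0),\quad(\theta^*,1,\tfrac12).
$$
The first triple and \eqref{eq:mean} give $\Psi(\theta_1,\theta')\le\Phi(\theta_1)-\Phi(\theta')+\Delta\le2\Delta$ for every $\theta'$. By the definition of $\widehat\theta$, it follows that $\Psi(\widehat\theta,\theta')\le3\Delta$ for every $\theta'$.

Put $u=\widehat\theta-\theta^*$, and note that $\sigma(u/2)\le\sigma(u)$. The other two triples and \eqref{eq:mean} show that for $\theta'=\theta^*$ and for $\theta'=(\widehat\theta+\theta^*)/2$,
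$$
\Phi(\widehat\theta)-\Phi(\theta')\le\Psi(\widehat\theta,\theta')+2\gamma\sigma^2(u)+\Delta\le2\gamma\sigma^2(u)+4\Delta.
$$
By Lemma \ref{lem:convex},
$$
R(\widehat f)+\tfrac14\sigma^2(u)\le R(\theta^*)+\lambda\|\theta^*\|^2+3\gamma\sigma^2(u)+6\Delta.
$$
Since $3\gamma=1/4$, the theorem follows. \qed

\begin{remark}
Replacing $k$ observations by arbitrary ones changes $\Psi$ by at most $(2M+1)k/N$. Hence Theorem \ref{thm:main} remains true under adversarial corruption of $k$ points, with an extra term $Cm^2k/N$. The procedure does not need to know $k$.
\end{remark}

\section{Efficient Regression}\label{sec:efficient}
In this section $H=\R^d$ and $\lambda=0$. We produce a short list of predictors by convex optimization, and then aggregate the list. Two lemmas are needed, and both are proved in the Appendix. The first is a fixed-design version of the reweighting method for mean estimation \cite{DL,DKP}. The second is a version of Audibert's star algorithm \cite{Audibert} for heavy-tailed responses; see also \cite{MVZ}.

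\begin{lemma}\label{lem:filter}
Let $V\subset\R^n$ be a given subspace and let $k\ge\max\{\dim V,1\}$. Let $Y_1,\dots,Y_n$ be independent, with means $\eta_i$ and $\E Y_i^2\le1$. One can compute $w\in[0,1]^n$ in polynomial time so that with probability at least $1-2e^{-k}$,
$$
\Big|\sum_{i=1}^n(w_iY_i-\eta_i)z_i\Big|\lesssim\sqrt k\,\|z\|_2\qquad\text{for every }z\in V.
$$
\end{lemma}

\begin{lemma}\label{lem:aggregate}
Let $\mathcal F$ be a finite set of functions with values in $[-1,1]$, and let $t\ge1$. From $n$ observations, and in time polynomial in $n$ and $|\mathcal F|$, one can find an average $\widehat f$ of two members of $\mathcal F$ such that with probability at least $1-e^{-t}$,
$$
R(\widehat f)\le\min_{f\in\mathcal F}R(f)+C\,\frac{\log|\mathcal F|+t}n.
$$
\end{lemma}

\subsection{A Short List of Predictors}
\begin{proposition}\label{prop:list}
Let $s\ge1$. From $2n$ observations one can compute, in time ${\rm poly}(n,d)\,e^{Cs}$, at most $e^{Cs}$ functions of the form $T_1\inr{\cdot,\theta}$ such that with probability at least $1-3e^{-s}$, one of them has excess risk at most $C(d+s)/n$.
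\end{proposition}
\begin{proof}
The zero function has excess risk at most $\E\eta^2\le1$, so we may assume that $n\ge10s$. Set $K=\lceil s3^{5s}\rceil$, $s_1=s+\log(4K)\lesssim s$ and $k=d+s_1$. Consider
$$
\varphi(z)=z^2-\tfrac9{10}(|z|-1)_+^2,
$$
and note that $\varphi(z)-z^2/10$ is convex.

Draw $K$ independent, uniformly distributed sets $J\subset\{1,\dots,2n\}$ of cardinality $n$. For each $J$, compute the weights of Lemma \ref{lem:filter} for the subspace $V=\{(\inr{X_i,\theta})_{i\in J}:\theta\in\R^d\}$. Then minimize the convex function
$$
G(z)=\sum_{i\in J}\big(\varphi(z_i)-2w_iY_iz_i\big)
$$
over $V$, up to an additive error $1$. If $\widehat z=(\inr{X_i,\theta_J})_{i\in J}$ is the solution, add $T_1\inr{\cdot,\theta_J}$ to the list.

For the analysis, fix $\theta^*$ with $R(\theta^*)\le\inf_\theta R(\theta)+1/n$. Put
$$
z^*=\inr{X,\theta^*},\qquad B=(|z^*|-1)_+,\qquad B'=2(1-\eta\,{\rm sign}(z^*))B.
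$$
Then $0\le B'\le4B$, and direct computation gives
\begin{align}
(z^*-\eta)^2&=(T_1(z^*)-\eta)^2+B'+B^2,\label{eq:id1}\\
\varphi(z^*)-2\eta z^*+\eta^2&=(T_1(z^*)-\eta)^2+B'+\tfrac1{10}B^2.\label{eq:id2}
\end{align}
The same computation shows that for every $z\in\R$,
\begin{equation}\label{eq:id3}
\varphi(z)-2\eta z+\eta^2\ge(T_1(z)-\eta)^2.
\end{equation}

\noindent\textbf{Step 1 - one of the sets misses the outliers.}
Let $Q=n\E B^2/s$ and $O=\{i\le2n:B_i^2>Q\}$. We claim that with probability at least $1-e^{-s}$,
\begin{equation}\label{eq:outliers}
|O|\le5s\qquad\text{and}\qquad\sum_{i\notin O}B_i^2\le5n\E B^2.
\end{equation}
This is trivial if $Q=0$. Otherwise, since $e^x\le1+2x$ on $[0,1]$, we have $\E\exp(\sum_i\min\{B_i^2/Q,1\})\le e^{4s}$. The sum in the exponent is therefore at most $5s$ with probability at least $1-e^{-s}$, which gives \eqref{eq:outliers}.

When $|O|\le5s\le n/2$, a random $J$ misses $O$ with probability at least $3^{-5s}$. Hence one of the $K$ sets misses $O$, except with probability $e^{-s}$.

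\smallskip
\noindent\textbf{Step 2 - estimates that hold for all the sets.}
Let $\PP_J$ be the empirical mean over $J$. The function
$$
h(x,y,z)=(T_1(z^*+z)-\eta)^2-(T_1(z^*)-\eta)^2+\tfrac1{40}\min\{z^2,1\},
$$
with $z^*$ and $\eta$ evaluated at $x$, is $5$-regular. For each $J$, with probability at least $1-4e^{-s_1}$, the conclusion of Lemma \ref{lem:filter} holds (apply it conditionally on the $X_i$), and so do
\begin{align}
\E h_u-\tfrac1{40}\sigma^2(u)&\le\PP_Jh_u+Ck/n\qquad\text{for every }u,\label{eq:J1}\\
\PP_JB'\one_{\{B^2\le Q\}}&\le\E B'+\tfrac12\E B^2+Cs/n.\label{eq:J2}
\end{align}
Here \eqref{eq:J1} is Theorem \ref{thm:dev}. For \eqref{eq:J2}, the variable is bounded by $4\sqrt Q$ and has second moment at most $16\E B^2$, so Bernstein's inequality bounds its deviation by $C(s\E B^2/n)^{1/2}$. By the union bound, these estimates hold for all $K$ sets with probability at least $1-e^{-s}$.

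\smallskip
\noindent\textbf{Step 3 - the risk.}
Suppose that all these events occur, and let $J$ miss $O$. Put $u=\theta_J-\theta^*$, and regard $z^*$ also as a vector in $V$. By strong convexity,
$$
G(\widehat z)-1\le G\Big(\frac{\widehat z+z^*}2\Big)\le\frac{G(\widehat z)+G(z^*)}2-\frac1{40}\|\widehat z-z^*\|_2^2.
$$
Thus $G(\widehat z)-G(z^*)\le2-\|\widehat z-z^*\|_2^2/20$. By Lemma \ref{lem:filter}, replacing $w_iY_i$ by $\eta_i$ changes this difference by at most
$$
C\sqrt k\,\|\widehat z-z^*\|_2\le\tfrac1{40}\|\widehat z-z^*\|_2^2+C_1k.
$$
Apply \eqref{eq:id2} and \eqref{eq:id3}, and then \eqref{eq:outliers} and \eqref{eq:J2}. This gives
$$
\PP_Jh_u\le\PP_J\big(B'+\tfrac1{10}B^2\big)+\frac{Ck}n\le\E B'+\E B^2+\frac{C_1k}n.
$$
The left-hand side of \eqref{eq:J1} equals $R(T_1\inr{\cdot,\theta_J})-R(T_1\inr{\cdot,\theta^*})$. By \eqref{eq:id1}, $R(T_1\inr{\cdot,\theta^*})+\E B'+\E B^2=R(\theta^*)$. Therefore $R(T_1\inr{\cdot,\theta_J})\le R(\theta^*)+Ck/n$.
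\end{proof}

\subsection{Proof of Theorem \ref{thm:efficient}}
If $N<4q$, return the zero function. Otherwise set $n=\lfloor N/4q\rfloor$ and $s=2+t/q$. Apply Proposition \ref{prop:list} to $q$ disjoint blocks of $2n$ observations each, and let $\mathcal F$ be the union of the lists. The probability that all the blocks fail is at most $(3e^{-s})^q\le e^{-t}=\delta/2$. Outside that event, some $f\in\mathcal F$ satisfies
$$
\mathcal E(f)\lesssim\frac{d+s}n\lesssim\frac{qd+t}N.
$$
At least $N/2$ observations remain unused, and $\log|\mathcal F|\lesssim q+t$. Applying Lemma \ref{lem:aggregate} to these observations completes the proof. The running time is ${\rm poly}(N,d)\,e^{Ct/q}$. \qed

\section*{Appendix}
\noindent\textbf{Proof of Lemma \ref{lem:filter}.}
We may assume that $V\ne\{0\}$. Let $u_1,\dots,u_n$ be the rows of a matrix whose columns form an orthonormal basis of $V$, and set $v_i=\sqrt k\,Y_iu_i$. It suffices to find $w$ with $\|\sum_iw_iv_i-\sum_i\E v_i\|_2\lesssim k$.

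We have $\sum_i\E\,v_i\otimes v_i\preceq kI$ and $\sum_i\E\|v_i\|_2^2\le k^2$. The functions $T_1(z)$ and $\min\{z^2,1\}$ are $2$-Lipschitz and are bounded in absolute value by $\min\{|z|,1\}$. Moreover, $|T_1(z)-z|\le z^2$. By symmetrization, contraction and Talagrand's inequality, with probability at least $1-2e^{-k}$, for every $a$ with $\|a\|_2\le1$,
\begin{equation}\label{eq:A1}\tag{A.1}
\sum_i\min\{\inr{v_i,a}^2,1\}\le C_1k,\qquad\Big|\sum_i\big(T_1(\inr{v_i,a})-\E\inr{v_i,a}\big)\Big|\le C_1k.
\end{equation}
Let $w\in[0,1]^n$ minimize, up to an additive error $1$,
$$
F(w)=\sum_i(1-w_i)+\Big\|\sum_iw_i\,v_i\otimes v_i\Big\|_{2\to2}.
$$
This is a semidefinite program. By the minimax theorem,
$$
\min F=\max_S\sum_i\min\{\inr{Sv_i,v_i},1\},
$$
where $S$ ranges over positive semi-definite matrices of trace $1$. Let $g$ be a centred gaussian vector with covariance $S$. Then $\min\{\inr{Sv,v},1\}\le4\E_g\min\{\inr{v,g}^2,1\}$ for every $v$. By \eqref{eq:A1}, $\sum_i\min\{\inr{v_i,g}^2,1\}\le C_1k(1+\|g\|_2^2)$. Hence $F(w)\le8C_1k+1$.

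Finally, $|w_iz-T_1(z)|\le(1-w_i)+w_iz^2$ for every $z$. Thus $\sum_iw_i\inr{v_i,a}$ differs from $\sum_iT_1(\inr{v_i,a})$ by at most $F(w)$, and the second part of \eqref{eq:A1} gives the claim. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:aggregate}.}
With $\gamma$ and $M$ as in Section \ref{sec:main}, set
$$
\Psi'(f,g)=\PP_n\Big[T_M\big((f-Y)^2-(g-Y)^2\big)-\gamma(f-g)^2\Big].
$$
For functions bounded by $1$, the difference of the losses has second moment at most $16\|f-g\|_{L_2}^2$. The truncation therefore changes its mean by at most $(\gamma/2)\|f-g\|_{L_2}^2$. By Bernstein's inequality and the union bound, with probability at least $1-e^{-t}$, for all $f,g\in(\mathcal F+\mathcal F)/2$,
$$
-2\gamma\|f-g\|_{L_2}^2-\Delta\le\Psi'(f,g)-\big(R(f)-R(g)\big)\le\Delta,
$$
where $\Delta=C(\log|\mathcal F|+t)/n$.

Let $f_1\in\mathcal F$ minimize $\max_{g\in\mathcal F}\Psi'(\cdot,g)$, and let $\widehat f$ maximize $\Psi'(f_1,\cdot)$ over $(f_1+\mathcal F)/2$. Let $f^*$ minimize the risk in $\mathcal F$, and put $a=\|f_1-f^*\|_{L_2}$.

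Since $\Psi'(f^*,g)\le\Delta$ for all $g\in\mathcal F$, we have $\Psi'(f_1,f^*)\le\Delta$. Hence $R(f_1)\le R(f^*)+2\gamma a^2+2\Delta$. Comparing $\widehat f$ with $\bar f=(f_1+f^*)/2$ gives $R(\widehat f)\le R(\bar f)+\gamma a^2/2+2\Delta$. As $R(\bar f)=(R(f_1)+R(f^*))/2-a^2/4$, we conclude that
$$
R(\widehat f)\le R(f^*)+\big(\tfrac32\gamma-\tfrac14\big)a^2+3\Delta\le R(f^*)+3\Delta.\eqno\square
$$

\end{document}
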